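\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\def\CC{\mathbb C}
\def\L{\mathcal L}
\def\X{\mathcal X}
\def\C{\mathcal C}
\def\Lie{\mathsf L}
\def\dbar{\bar\partial}
\def\eps{\varepsilon}

\begin{document}

\title{Einstein Edges on Every Oriented Four-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed oriented smooth $4$-manifold carries an Einstein metric with H\"older edge-cone singularities along a smoothly embedded surface, all cone angles being less than $2\pi$. We first fold an achiral Lefschetz fibration to obtain an almost Einstein orbifold metric. We then cancel the obstructions to correcting it by introducing small cone deficits along a large family of disjoint minimal tori.
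\end{abstract}

\section{Introduction}

A Riemannian metric $g$ is \emph{Einstein} if $\Ric=\lambda g$ for a constant $\lambda$. Many closed $4$-manifolds admit no such metric, since the Hitchin--Thorpe inequality $2\chi\geq 3|\tau|$ is necessary \cite{bes}. Atiyah and LeBrun \cite{al} asked what remains of this obstruction when $g$ may have a conical singularity of angle $2\pi\beta$ along an embedded surface $\Sigma\subset M$. They obtained the inequalities
$$(2\chi\pm3\tau)(M)\geq(1-\beta)\left(2\chi(\Sigma)\pm(1+\beta)[\Sigma]^2\right),$$
and LeBrun \cite{leb} later found further obstructions by Seiberg--Witten theory. These are all conditions on the pair $(M,\Sigma)$. They leave open the basic existence question: which $4$-manifolds carry such a metric for \emph{some} choice of $\Sigma$? We will show that all oriented ones do.

Let $\Sigma\subset M$ be a smooth closed embedded surface, possibly disconnected, and let $\beta$ be a locally constant positive function on $\Sigma$. We call a smooth metric $g$ on $M-\Sigma$ a \emph{H\"older edge-cone metric} if there is a $\mu>0$ such that every $p\in\Sigma$ is the center of transverse polar coordinates $(x^1,x^2,\rho,\theta)$ in which
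\begin{equation}\label{def}
g=|dx|^2+d\rho^2+\beta^2\rho^2d\theta^2+O\big((|x|+\rho)^\mu\big).
\end{equation}
The error is measured in the model metric, and is uniform in $p$.

\begin{main}\label{A}
Let $M$ be a closed connected oriented smooth $4$-manifold, and let $\eta>0$. There is a smoothly embedded closed surface $\Sigma\subset M$, and a H\"older edge-cone metric $g$ on $(M,\Sigma)$ with
$$\Ric=-g\quad\text{on } M-\Sigma,$$
all of whose cone angles are less than $2\pi$. Each component of $\Sigma$ is
\begin{enumerate}
\item[(i)] a surface of genus at least $2$, with cone angle $2\pi/3$; or
\item[(ii)] a torus with cone angle $\pi$; or
\item[(iii)] a torus with cone angle in $(2\pi-\eta,2\pi)$.
\end{enumerate}
Near the components of types {\rm (i)} and {\rm (ii)}, $g$ is a smooth orbifold metric.
\end{main}

Thus no invariant of $M$ alone obstructs Einstein metrics of this kind. The theorem applies equally to $S^1\times S^3$, to arbitrary connected sums, and to every smooth structure on a given oriented topological manifold.

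Along the orbifold components, $g$ is an edge-cone metric in the exact sense of \cite{al}. Along those of type (iii) we prove \eqref{def} with $\mu=3/4$. H\"older control is the usual setting for angles near $2\pi$ in K\"ahler geometry \cite{don}, but it is weaker than the conormal expansion assumed in \cite{al}, which we do not prove.

The bound on the angles is essential to the meaning of the theorem. Iori and Piergallini \cite{ip} showed that $M$ is a simple cover of $S^4$ branched along an embedded surface, so that the round metric pulls back to one with cone angle $4\pi$. Such a metric has negative curvature concentrated on $\Sigma$, and no equation has been solved in producing it. The known sources of examples with angles less than $2\pi$ all require special structure on $M$. They include K\"ahler--Einstein theory \cite{bre,don,jmr}, the hyperbolic constructions of \cite{and,fp,lm}, and the recent torus-invariant metrics of \cite{bl,ls,ozu}. Constant curvature cannot suffice in general, because the signature formula of \cite{al} forces $\tau(M)=0$ when $W=0$ and the normal bundle of $\Sigma$ is flat.

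Our starting point, in \S\ref{folds}, is a theorem of Baykur, which lets us write $M$ as the quotient of an achiral Lefschetz fibration by an involution. Placing many cone points on the base makes it hyperbolic and very large. In \S\ref{cores} this gives almost Einstein metrics, which are K\"ahler--Einstein near the singular fibers and almost products of hyperbolic surfaces elsewhere; compare the adiabatic limit of Fine \cite{fine}. Their correction is obstructed by the moduli of both base and fiber.

To remove the obstructions, we allow small cone deficits along minimal tori, each close to a product of closed geodesics. The deficits are free parameters, but they must be \emph{positive}. By duality, this suffices provided that no infinitesimal Einstein deformation weakly increases the areas of all the tori. We prove the underlying statement about surfaces in \S\ref{nets}, choose the tori in \S\ref{tori}, and derive the linear estimate in \S\ref{tension}. The nonlinear equation is solved in \S\ref{solve}.

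Some of the ideas have precedents elsewhere. Pinning down a hyperbolic structure by the lengths of a system of curves goes back to Kerckhoff \cite{ker}, and wrapped strings are used to constrain moduli in cosmology \cite{bv}. That a conical defect must obey an equation of motion is familiar from the theory of cosmic strings \cite{vic}.

Throughout, a \emph{limit} is a pointed smooth limit along a subsequence, taken in orbifold charts where appropriate. We write $\Lie$ for the Lie derivative. A \emph{TT tensor} is a trace-free, divergence-free symmetric $2$-tensor.

\section{Fibrations and Folds}\label{folds}

Baykur \cite{bay}, refining work of Etnyre and Fuller \cite{ef}, proved that every closed oriented smooth $4$-manifold can be written as $M=X_1\cup X_2$ with the following properties. Both $X_1$ and $\overline{X}_2$ are Lefschetz fibrations over the disc, with the same connected fiber $Z$, where $\partial Z\neq\emptyset$. Their vanishing cycles are homologically non-trivial in $Z$. Finally, they induce the same open book on their common boundary.

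By a \emph{$k$-system} on a closed surface we mean an ordered set of $k$ disjoint simple closed curves with connected complement, up to isotopy.

\begin{prop}\label{fold}
For each $k$ there is a closed $4$-manifold $Y$, an achiral Lefschetz fibration $\varpi:Y\to S^2$ with fibers of genus at least $2k+1$ and non-separating vanishing cycles, and an involution $\iota$ of $Y$ covering reflection in the equator, such that:
\begin{enumerate}
\item[(a)] There are no critical values on the equator. The fixed set of $\iota$ is a union of tori, meeting each equatorial fiber in a union of circles, called \emph{ovals}. The quotient $Y/\iota$ is diffeomorphic to $M$.
\item[(b)] Over a neighborhood of the closed upper hemisphere $D_+$ there is a monodromy-invariant $k$-system $P_0$. In equatorial fibers, its curves are disjoint from, and not isotopic to, the ovals and the curves of $\iota P_0$.
\end{enumerate}
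\end{prop}

\begin{proof}
Both halves of $S^4=(S^1\times B^3)\cup(S^2\times D^2)$ fiber over the disc with annular fiber. The first has no critical points; the second has two, of opposite chirality, with the core circle as vanishing cycle. The induced open books agree. Take boundary connected sums of Baykur's decomposition with $2k+2$ copies of this one. This does not change $M$, although $X_2$ now has critical points of both chiralities. It adds $2k+2$ holes to $Z$, in a planar region avoided by the vanishing cycles of $X_1$. Let $P_0$ consist of $k$ disjoint curves in this region, each surrounding two of the new holes.

Arrange that all critical values are distinct, and glue $X_1$ to $X_2$ along the neighborhood $\partial Z\times D^2$ of the binding only. The result is an achiral Lefschetz fibration $X\to D^2$ whose fiber is the double of $Z$. The identification of the pages defines a fiberwise involution $c$ of $\partial X$ exchanging the two copies of $Z$, and $M$ is recovered from $X$ by identifying $x$ with $c(x)$. Let $Y$ be two copies of $X$ glued by $c$, and let $\iota$ exchange them. The ovals are the circles of $\partial Z$, and the assertions follow.
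\end{proof}

\section{Nets and Lengths}\label{nets}

A \emph{net} is a set $A\subset\CC$ whose points are at mutual distances at least $1$, and which is of one of two kinds. It is \emph{full} if every point of $\CC$ lies within distance $2$ of $A$. It is a \emph{half net} if it lies in $\{\im z\geq0\}$, is invariant under $z\mapsto z+2$, and comes within distance $2$ of every point of this half-plane.

Let $B_A$ be $\CC$ with its complete hyperbolic orbifold metric of cone angle $2\pi/3$ at each point of $A$. Apply the Schwarz lemma, first restricting to a disc and then forgetting all but four suitably placed cone points. This shows that the hyperbolic density is comparable to $(1+\dist(z,A))^{-1}$ away from $A$, with uniform conical behavior near $A$. Any limit of such metrics is therefore complete, and so is the hyperbolic metric of the limiting net. In particular, the $B_A$ form a compact family. Since the cone angles are less than $\pi$, a simple closed curve with at least two cone points on each side has a simple geodesic representative avoiding $A$.

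A TT tensor $q$ on a hyperbolic surface is an infinitesimal deformation through hyperbolic metrics. We identify it with a Beltrami differential, in such a way that the trace-free part of $\Lie_Xg$ corresponds to $\dbar X^{1,0}$. For a closed geodesic $\gamma$, put
$$D_\gamma(q)=\frac{1}{2\ell_\gamma}\int_\gamma q(\gamma',\gamma').$$
This is the derivative of $\log\ell_\gamma$, and $|D_\gamma(q)|\leq\frac12\sup|q|$.

\begin{lem}\label{expand}
There is a universal constant $L$ with the following property. Let $\C$ be the set of simple closed geodesics of length less than $L$ on $B_A$, and let $q$ be a TT tensor with $D_\gamma(q)\geq0$ for all $\gamma\in\C$.
\begin{enumerate}
\item[(i)] If $A$ is full and $q$ is bounded, then $q=0$.
\item[(ii)] Let $A$ be a half net, and let $q=\dbar(a\,\partial_z)$ with $a$ continuous. Suppose that $q$ and $a\,\partial_z$ have bounded hyperbolic norm on $\{\im z\leq-1\}$, and that $|q|+|a|\leq Ce^{-c\im z}$ on $\{\im z\geq-1\}$ for some $c>0$. Then $a=0$ and $q=0$.
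\end{enumerate}
\end{lem}

\begin{proof}
On the orbifold universal cover $H^2$ we have $q=\Lie_Xg$ for a vector field $X$, unique up to Killing fields. Dots will denote rates of change under $X$.

Let $\tilde A\subset H^2$ be the preimage of $A$, and consider its Delaunay tessellation; see \cite{deb}. Each cell is inscribed in a circle or horocycle enclosing no point of $\tilde A$. For full nets, the circumradii are universally bounded. For a half net, each lift of the lower half-plane is a horodisc up to bounded distance, and is preserved by a parabolic symmetry $\tau$ of $\tilde A$. It contributes one cell inscribed in a horocycle, with $\tau$-periodic sides. The other cells are compact and of universally bounded diameter. Indeed, a large empty disc lies near one of these horodiscs, and if it had two distant points of $\tilde A$ on its boundary, it would contain a $\tau^{\pm1}$-translate of one of them. Cells have trivial stabilizers, so their sides and diagonals project to simple arcs or loops.

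\emph{Distances.} Consider a simple geodesic arc or loop of length $d$ with its ends at cone points. For an arc between distinct points, the closed geodesic surrounding it has length $\ell$ given by $\cosh(\ell/2)=\frac34\cosh d-\frac14$. A loop divides the cone angle as $\theta_1+\theta_2=2\pi/3$. The closed geodesics on its two sides satisfy
$$\cosh(\ell_i/2)=\cosh(d/2)\sin(\theta_i/2),$$
with the left side replaced by $\cos(\pi/3)$ if that side contains a single cone point \cite[\S2.3]{bus}. One of the $\dot\theta_i$ is non-positive. Thus $\dot d\geq0$ in both cases, provided $2d<L$. Choose $L$ so that this applies, with room to spare, to all sides and diagonals of compact cells, and to the sides of the horocyclic cells and their diagonals joining next-but-one vertices.

\emph{Areas.} For a polygon inscribed in a circle of radius $R$,
\begin{equation}\label{area}
(\text{Area})^{\displaystyle\cdot}=\sum_e\tanh(\ell_e/2)\tan\varphi_e\;\dot\ell_e .
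\end{equation}
Here $\varphi_e$ is the angle between the side $e$ and a radius through an endpoint, positive if the center is on the inner side of $e$. To see this, note that $e$ sweeps out area at a rate equal to $\tanh(\ell_e/2)$ times the sum of the normal velocities of its endpoints. Since $\cos\varphi_e=\tanh(\ell_e/2)/\tanh R$, the difference of the two sides of \eqref{area} is a sum over vertices, at each of which the two incident sides contribute opposite multiples of the velocity tangent to the circle.

Cut each horocyclic cell into triangles with one ideal vertex. The same formula holds for these, with only the finite side contributing. Their angles vary by integrals of $q$ and $\nabla q$ along the infinite sides against exponentially decaying weights. Let $w_e$ be the sum of the two coefficients of $\dot\ell_e$ coming from the two sides of an edge $e$. The Delaunay condition says that $\varphi_e+\varphi_e'>0$, so $w_e>0$.

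The area of a cell varies by minus the variation of its angle sum, and the angles at each cone point have fixed sum. Let $\chi>0$ be a function on $\CC$ with $|\nabla\log\chi|\leq\delta\leq1$, for which the sums below converge. Multiplying the relation at each vertex by $\chi$ and summing gives
\begin{equation}\label{balance}
\sum_e\chi_ew_e\dot\ell_e\leq C\delta\sum_T\chi_TN_T .
\end{equation}
Here the sums are over edges and cells in $B_A$, $\chi$ is evaluated at one of their finite vertices, and $N_T$ is the largest variation of a finite side or an angle of $T$.

\emph{Rigidity.} If the sides of a compact cell are stationary and its diagonals do not decrease, then its angles do not decrease. Their sum is stationary by \eqref{area}, so the cell is infinitesimally rigid.

Suppose now that $\dot\ell_e=0$ for all edges. The angles of the horocyclic cells do not decrease either, so they are stationary by the relations at the vertices. All cells are then rigid, and we can subtract a Killing field to make $X$ vanish on $\tilde A$. It follows that $X$ descends to $B_A$, and that near $A$ it is bounded by the local supremum of $|q|$. Since $q$ is TT, $\nabla^*\nabla X+X=0$. If $X$ is bounded, the maximum principle gives $X=0$.

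In case (i), $X$ is indeed bounded. In case (ii), the Jacobi equation along geodesics entering the horodisc shows that $|X|$ grows at most like the exponential of the depth. So the $\partial_z$-component $X^z$ grows at most polynomially in $|\im z|$. The entire function $X^z-a$ has polynomial growth and decays as $\im z\to+\infty$, so it vanishes. Hence $X$ is again bounded, and $a=0$. It remains to show that all $\dot\ell_e$ vanish.

\emph{Case} (i). We have $N_T\leq C\sum w_e\dot\ell_e$, summed over edges within a universal distance of $T$. For otherwise we could pass to a limit of nets, in which $T$ converges into a cell $T_\infty$. The sides of $T_\infty$ are limits of Delaunay edges with $w_e$ bounded below, and its diagonals are limits of simple arcs or loops. After normalizing, we would obtain a non-trivial motion of $T_\infty$ with stationary sides and non-decreasing diagonals, which is impossible. Now \eqref{balance}, with $\chi=e^{-\delta|z|}$ and $\delta$ small, gives $N_T=0$ for all $T$.

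\emph{Case} (ii). Take $\chi=e^{-\delta|\re z|}$. Since $N_T\leq Ce^{-c\im z}$, the right side of \eqref{balance} stays bounded as $\delta\to0$. Thus $\sum w_e\dot\ell_e<\infty$. Every limit of translates of $(q,a)$ by $z\mapsto z+2n$, $|n|\to\infty$, therefore has all $\dot\ell_e=0$, and so vanishes. It follows that $N_T\to0$ as $|\re z|\to\infty$. The right side of \eqref{balance} now tends to zero with $\delta$, so all $\dot\ell_e$ vanish.
\end{proof}

\begin{lem}\label{quant}
There is a constant $C_0$, and for each $\kappa>0$ a radius $R(\kappa)$, such that for every full net and every bounded TT tensor $q$:
\begin{enumerate}
\item[(a)] some $\gamma\in\C$ has $D_\gamma(q)\leq-C_0^{-1}\sup|q|$;
\item[(b)] every Euclidean disc of radius $R(\kappa)$ contains some $\gamma\in\C$ with $D_\gamma(q)\leq\kappa\sup|q|$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize $\sup|q|=1$. If (a) fails, take a limit of counterexamples based at points where $|q|\geq\frac12$. If (b) fails, take a limit based at the centers of larger and larger discs; it has $D_\gamma\geq\kappa$ on $\C$. Either limit contradicts Lemma \ref{expand}(i).
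\end{proof}

By compactness, there is also a universal $k$ such that each simple closed geodesic of length at most $L+1$ on any $B_A$ comes within Euclidean distance $2$ of fewer than $k$ others. We fix this $k$, and take $Y$ from Proposition \ref{fold}.

\section{Bases and Cores}\label{cores}

Restrict the Kuranishi family of an irreducible stable curve with one node to a small disc transverse to the discriminant. This gives a holomorphic Lefschetz fibration $\X\to\{|z|<2\}$ with a single singular fiber, over $0$. Its Kodaira--Spencer class is non-zero at each smooth fiber, and we may assume that it has a holomorphic section.

Choose disjoint coordinate discs $\{|z|<2\}$ about the critical values of $\varpi$, away from the equator, and identify $Y$ over each of them with $\X$. We use the conjugate coordinate on the base when the chirality requires it. Write $\Delta=\{|z|<1\}$, and call the discs $\{|z|<\frac12\}$ the \emph{holes}. Extend the conformal structures of the fibers smoothly over the rest of $S^2$, and give each smooth fiber $F_b$ its hyperbolic metric. Fix also a horizontal distribution away from the singular fibers, and a conformal metric $ds$ on $S^2$ equal to $|dz|$ on each $\Delta$. All of these choices, and all later ones, are made $\iota$-invariantly.

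The construction has two large parameters. We will fix $N$ first, and then let $K\to\infty$. Put $t=\min(\frac12,1-|z|)$ on each $\Delta$, and $t=0$ elsewhere. Set
$$\sigma=\frac{N\,ds}{\max(t,1/K)},$$
and let $r$ be the $\sigma$-distance to the holes. The metric $\sigma/N$ has bounded geometry up to bi-Lipschitz equivalence, uniformly in $K$. So $\sigma$-balls of radius $R$ have area at most $C_Ne^{CR/N}$, with $C$ independent of $N$ and $K$, and $\sigma$ converges locally to the Euclidean metric as $N\to\infty$.

In $(\Delta,N|dz|/t)$, choose a maximal $1$-separated subset $A_N$ of $\{|z|\geq\frac12\}$ among those invariant under rotation by $2\pi/\lfloor\pi N\rfloor$. Choose $A_{N,K}\subset S^2$ to be $1$-separated for $\sigma$, equal to $A_N$ where $t\geq2/K$, at distance at least $\frac12$ from the equator, and within distance $2$ of every point outside the holes.

Give $(\Delta,A_N)$ and $(S^2,A_{N,K})$ their hyperbolic orbifold metrics with cone angle $2\pi/3$. The Schwarz lemma argument of \S\ref{nets} applies to both, and shows the following.
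\begin{itemize}
\item As $N\to\infty$, their limits at points with $r\to\infty$ are orbifolds $B_A$ with $A$ full. At points within bounded $\sigma$-distance of the edge of a hole, they are orbifolds $B_A$ with $A$ a half net.
\item In a hole, the hyperbolic density is comparable to $(N^{-1}+\frac12-|z|)^{-1}$.
\item For fixed $N$, the two metrics are asymptotic on $\{t\geq\frac12K^{-1/2}\}$ as $K\to\infty$.
\end{itemize}

We regard $Y$ and $\X|_\Delta$ as orbifolds, with angle $2\pi/3$ along the fibers over the cone points. Away from the singular fibers, let $g^\flat$ be the orthogonal sum of the hyperbolic metrics of base and fiber. The fibration is fixed while the base is being expanded. Thus, along any sequence of points that stay within bounded $\sigma$-distance of the complement of the holes, and at which $\sigma/ds\to\infty$, the metric $g^\flat$ converges to a product $B\times F$ of hyperbolic surfaces. We call such sequences \emph{adiabatic}.

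\begin{prop}\label{ke}
For large $N$, the orbifold $\X|_\Delta$ has a complete K\"ahler metric $g_N$ with $\Ric=-g_N$. It has bounded geometry uniformly in $N$, and is uniformly equivalent to $g^\flat$ over $\{|z|\geq\frac14\}$. Moreover, $g_N-g^\flat\to0$ smoothly along every adiabatic sequence.
\end{prop}

\begin{proof}
The relative canonical bundle is relatively ample. Choose a Hermitian metric on it whose curvature form $\omega_v$ is positive on $\ker d\varpi$, and which is induced by the hyperbolic metrics of the fibers when $|z|\geq\frac14$. With the area form $\omega_B$ of the base, it determines a volume form whose Ricci form is $-(\omega_B+\omega_v)$.

Choose $C$ so that $\omega_v+Ci\,dz\wedge d\bar z>0$ over $\{|z|\leq\frac12\}$. Let $u$ be $C(|z|^2-\frac14)$, cut off to zero between $|z|=\frac12-2\nu$ and $|z|=\frac12-\nu$. In this annulus $i\partial\dbar u=O(\nu^{-1})$, while the coefficient of $\omega_B$ is at least a constant times $\nu^{-2}$ there and beyond, once $N>1/\nu$. So, for a fixed small $\nu$ and all large $N$,
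$$\omega_0=\omega_B+\omega_v+i\partial\dbar u$$
is a complete K\"ahler form of uniformly bounded geometry. It is minus the Ricci form of a volume form $\Omega$. With $\Omega$ suitably normalized, $f=\log(\Omega/\omega_0^2)$ is uniformly bounded with all its derivatives. Along adiabatic sequences, $\omega_0$ is asymptotic to $g^\flat$ and $f\to0$.

We now use the theorem of Cheng and Yau \cite{cy}, whose proof is unchanged for orbifolds; see also \cite{ty}. On a complete K\"ahler space of bounded geometry, with $f$ bounded in all $C^j$, the equation
$$(\omega_0+i\partial\dbar\phi)^2=e^{\phi+f}\omega_0^2$$
has a solution giving an equivalent metric, and the bounds on the solution depend only on those of the data. This gives $g_N$. In an adiabatic limit, $\phi$ becomes a bounded solution with $f=0$, so it vanishes by the maximum principle.
\end{proof}

Let $r_K$ be the value of $r$ at which $t=K^{-1/2}$. Define an orbifold metric $g_0$ on $Y$ by using $g_N$ where $r\leq r_K$, using $g^\flat$ where $r\geq r_K+1$, and interpolating. Write
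$$E(g)=\Ric(g)+g,\qquad G(g)=E(g)-\tfrac12\big(\tr_gE(g)\big)g,$$
so that $G(g)$ is divergence-free. For fixed $N$,
\begin{equation}\label{error}
E(g_0)=0\ \text{ on }\{r\leq r_K\},\qquad \|E(g_0)\|_{C^j}\to0\ \text{ as }K\to\infty,
\end{equation}
for every $j$. From now on $K$ is always large in terms of $N$.

\section{Tori and Labels}\label{tori}

Let $\C$ now denote the set of simple closed geodesics of length less than $L$ in the base $(S^2,A_{N,K})$. For large $N$ these have bounded $\sigma$-diameter, and stay within bounded $\sigma$-distance of the complement of the holes. Color them with $k$ colors, so that distinct geodesics within $\sigma$-distance $1$ have different colors. We will give each $\gamma$ meeting $D_+$ a \emph{label}, which is a simple closed geodesic $\alpha$ in the fiber. Call two $k$-systems \emph{adjacent} if their $2k$ curves are disjoint and pairwise non-isotopic.

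\begin{lem}\label{systems}
Let $F$ be a closed hyperbolic surface of genus at least $2k+1$.
\begin{enumerate}
\item[(a)] Any two $k$-systems are joined by a chain of adjacent ones.
\item[(b)] For each TT tensor $\phi\neq0$ there is a $k$-system all of whose curves have $D_\alpha(\phi)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
The mapping class group acts transitively on $k$-systems. For (a), as in \cite{put}, it is enough to join one system $P$ to its images under a set of generators and their inverses. Use Lickorish's twists, and let $P$ consist of the first $k$ meridians. Each twisting curve meets or equals at most one meridian. So $k$ of the remaining meridians form a system adjacent both to $P$ and to its image.

For (b), Thurston \cite[Theorem 5.1]{thu} showed that $\alpha\mapsto D_\alpha$ extends to an embedding of the sphere of projective measured laminations as the boundary of a convex neighborhood of zero in the cotangent space of Teichm\"uller space. Thus $D_\lambda(\phi)<0$ on a non-empty open set of laminations. This set contains the attracting lamination of some pseudo-Anosov map, and the iterates of every simple closed curve converge to that lamination \cite{flp}. Apply a high iterate to any $k$-system.
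\end{proof}

The fibers outside the holes form a compact family, independent of $N$ and $K$. So there is a $c>0$ and a finite cover of this part of $D_+$ by trivializing discs, each with a finite list of $k$-systems, with the following property. For each fiber over a given disc and each TT tensor $\phi$ on it, some system on the list has $D_\alpha(\phi)\leq-c\sup|\phi|$ for all its curves. Put $R=R(c/C_0)+1$.

By default, label a geodesic of color $j$ by the $j$th curve of $P_0$. For a system $P$ on one of the lists, choose a chain $P_0,P_1,\dots,P_n=P$. An \emph{island} for $P$ is a $\sigma$-disc made of concentric annuli, in which we use $P_1,\dots,P_{n-1}$ successively in place of $P_0$, surrounding a central disc in which we use $P$. Each geodesic is assigned to a region containing one of its points. We make the annuli so wide that geodesics within distance $1$ are assigned to the same or consecutive regions, and the central disc so large that all geodesics in a concentric disc of radius $R$ are assigned to it.

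The islands have size bounded independently of $N$ and $K$. For large $N$ we can therefore place well-separated islands in $D_+$, away from the equator and the holes, so that each point outside the holes is within a fixed distance $R'$ of an island for every system on the list of some disc containing it. Geodesics within distance $1$ then always have disjoint, non-isotopic labels.

Consider the tori $\gamma\times\alpha$ for all labeled $\gamma$, together with their images under $\iota$. Every $\gamma\in\C$ lies under at least one of them. By Proposition \ref{fold}(b) they are disjoint from one another and from the fixed set of $\iota$. They also avoid the cone fibers. By compactness, these separations are uniform.

In a product of hyperbolic surfaces, $\gamma\times\alpha$ is totally geodesic, and its Jacobi operator is $\nabla^*\nabla+1$. For large $N$, each of our tori therefore deforms to a nearby $g_0$-minimal torus $T_i$, whose Jacobi operator $J_i$ is uniformly invertible. Put $T=\bigcup T_i$. Choose disjoint tubes about the $T_i$, with uniformly controlled coordinates $(x,y)$, where $x$ ranges over a flat torus, $T_i=\{y=0\}$, and the $\partial/\partial y^j$ are normal along $T_i$. Let $\rho$ be a smooth positive function on $Y-T$, equal to $|y|$ near $T$ and constant outside the tubes.

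We next describe how a cone deficit is introduced along $T_i$. Given a metric $\hat g$ near $g_0$, restrict $\hat g^{-1}$ at each point to the span of $dy^1,dy^2$. This defines an inner product on the $y$-plane. Let $\vartheta$ be the unit angular $1$-form of that inner product at the point $y$, and put
$$Q_i(\hat g)=\chi(|y|)\,\vartheta\otimes\vartheta,$$
where $\chi$ is a cutoff equal to $1$ near $0$. Near $T_i$, this is a smooth function of $y/|y|$ and of the pointwise value of $\hat g$. If $\hat g$ has constant coefficients, then $\hat g-\delta Q_i(\hat g)$ is, near $T_i$, a flat cone of angle $2\pi\sqrt{1-\delta}$. Thus the terms of order $\rho^{-2}$ cancel in
$$S_i=\frac{d}{d\delta}\Big|_{\delta=0}E\big(g_0-\delta Q_i(g_0)\big)\qquad\text{on } Y-T,$$
and $S_i=O(\rho^{-1})$.

A cone with this angle has curvature $\pi\delta+O(\delta^2)$ concentrated at its tip. Freezing coefficients, we find for any smooth $\hat g$ the distributional identity
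\begin{equation}\label{dirac}
-G'_{\hat g}\big(Q_i(\hat g)\big)=\mathcal G_i-\pi\,\hat g|_{T_i}\,[T_i].
\end{equation}
Here $\mathcal G_i=O(\rho^{-1})$ is the pointwise value of the left side, $[T_i]$ is the area measure of $T_i$, and $\hat g|_{T_i}$ is the tangential part of $\hat g$.

Let $\L=\nabla^*\nabla-2\mathring R$ be the Einstein operator. On an Einstein background, $G'$ is formally self-adjoint and annihilates TT solutions of $\L h=0$. For such $h$, \eqref{dirac} gives $\langle S_i,h\rangle=\pi\int_{T_i}\tr_{T_i}h$, where the brackets denote the $L^2$ pairing. In particular, on a product $B\times F$, with $T_i=\gamma\times\alpha$ and with TT tensors $q$ on $B$ and $\phi$ on $F$,
\begin{equation}\label{pair}
\langle S_i,q+\phi\rangle=2\pi\,\ell_\gamma\ell_\alpha\big(D_\gamma(q)+D_\alpha(\phi)\big).
\end{equation}

\section{Tension and Balance}\label{tension}

We will use two kinds of limits of $(Y,g_0)$ together with its tori. A \emph{flat model} is a limit as $N\to\infty$ at points with $r\to\infty$. It is a product $B_A\times F$ with $A$ full, and the class of flat models is closed under further limits. A \emph{core} is a limit as $K\to\infty$, with $N$ fixed, at a point over a hole. It is $(\X|_\Delta,g_N)$. On any limit space, call a symmetric $2$-tensor $h$ \emph{expanding} if
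$$\L h=0\qquad\text{and}\qquad\langle S_i,h\rangle\geq0\ \text{ for all } i.$$

\begin{lem}\label{flat}
There is an $\eps>0$ such that no flat model carries a non-zero expanding tensor with $|h|\leq Ce^{2\eps|z|}$.
\end{lem}

\begin{proof}
Suppose first that $h$ is bounded. On $B_A\times F$, the operator $\L$ acts as $\nabla^*\nabla+2$ on multiples of the two factor metrics, as $\nabla^*\nabla$ on mixed tensors, and as $\nabla^*\nabla-2$ on trace-free tensors of either factor. On a hyperbolic surface, $\nabla^*\nabla\geq1$ on $1$-forms, and $\nabla^*\nabla-2\geq0$ on trace-free tensors; on $F$ the kernel of the latter consists of the TT tensors.

Decompose in eigenspaces on $F$. Then $\L$ has a positive lower bound, except on trace-free tensors $q$ pulled back from $B_A$, and on functions $\phi$ from $B_A$ to the TT tensors of $F$. Since $B_A$ has quadratic area growth, integration by parts against a slowly decaying exponential weight shows that $h=q+\phi$. The bounded $1$-form $\dv q$ is annihilated by $\nabla^*\nabla+1$, so $q$ is TT. The function $\phi$ is bounded and harmonic on $\CC$, hence constant.

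Write $\|\cdot\|$ for the supremum norm. By \eqref{pair}, every $\gamma\in\C$ has $D_\gamma(q)\geq-\frac12\|\phi\|$. Lemma \ref{quant}(a) gives $\|q\|\leq\frac12C_0\|\phi\|$. In the center of a suitable island, \eqref{pair} shows that every $\gamma\in\C$ has $D_\gamma(q)\geq c\|\phi\|$. But Lemma \ref{quant}(b) provides one such $\gamma$ with
$$D_\gamma(q)\leq\frac{c}{C_0}\|q\|\leq\frac c2\|\phi\|.$$
Thus $\phi=0$, and then $q=0$.

If the lemma failed for a sequence $\eps_n\to0$, we could base the counterexamples at points where $e^{-3\eps_n|z|}|h_n|$ is maximal. After normalization they would converge to a non-zero bounded expanding tensor, which we have excluded.
\end{proof}

We fix this $\eps$. The next lemma accounts for the singular fibers, near which there are no tori.

\begin{lem}\label{core}
If $N$ is large, no core carries a non-zero expanding tensor with $|h|\leq Ce^{-3\eps r/4}$.
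\end{lem}

\begin{proof}
For large $N$, such an $h$ and its derivatives are in $L^2$. We use Koiso's formul{\ae} \cite{koi}, \cite[Chapter 12]{bes} for a K\"ahler metric with $\Ric=-g$. On Hermitian tensors, $\L$ is the Hodge Laplacian on $(1,1)$-forms plus $2$. On anti-Hermitian tensors, it is twice the Dolbeault Laplacian on $(0,1)$-forms with values in $T^{1,0}$. Hence $h$ is anti-Hermitian and, regarded as such a form, satisfies $\dbar h=0$ and $\dbar^*h=0$.

\emph{A primitive.} For each fiber $F_z$ of $\X$ we have $H^0(F_z,T\X|_{F_z})=0$. For smooth fibers this follows from the non-vanishing of the Kodaira--Spencer class. On the singular fiber, the $dz$-component of a section is constant and vanishes at the node. So the section is tangent to the fiber and zero at the node, and it vanishes by stability.

Thus $\varpi_*T\X=0$, and $R^1\varpi_*T\X$ is a vector bundle on $\{|z|<2\}$. The class of $h$ defines a holomorphic section of this bundle over $\Delta-A_N$. Since $g_N$ dominates a fixed smooth metric on $\X$, and is comparable to it on vertical vectors over $\{|z|\geq\frac14\}$, this section is bounded there by $C\sup_{F_z}|h|$. It therefore extends across $A_N$ and tends to zero at $\partial\Delta$, so it vanishes. As $\Delta-A_N$ is Stein,
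$$h=\dbar V$$
for a smooth $(1,0)$-vector field $V$ defined away from the cone fibers. The equation $\dbar^*h=0$ becomes
\begin{equation}\label{Veq}
\nabla^*\nabla V+V=0.
\end{equation}

Let $a(z)$ be the value of $dz(V)$ on the holomorphic section of $\X$, and let $H$ be the horizontal lift of $\partial_z$. For $|z|\geq\frac14$ we have, with constants independent of $N$,
\begin{equation}\label{fiberest}
|a|+|\dbar a|\leq C\sup_{F_z}|h|,\qquad |V-aH|_{g_N}\leq C\sup_{F_z}|h| .
\end{equation}
Indeed, the elliptic estimate for $\dbar$ on $T\X|_{F_z}$, in the fixed metric, bounds $V$ in that metric. This controls $a$ and the vertical part of $V$. The estimate for the function $dz(V)$ on $F_z$ controls the horizontal part of $V-aH$. Finally, $\dbar a$ is a component of $h$ along the section. In particular, $a$ extends continuously across $A_N$ and tends to zero at $\partial\Delta$.

\emph{Normalization.} Suppose that non-zero examples exist for a sequence $N\to\infty$. Put $\rho_1=\frac12-\frac1{2N}$ and $\rho_2=\frac12-\frac1N$. On the fibers over $|z|=\rho_1$, \eqref{fiberest} bounds $|V|_{g_N}$ by $C(N|a|+\sup_{F_z}|h|)$. By \eqref{Veq} and the maximum principle, the supremum of this bound controls $V$ over $|z|\leq\rho_1$, and hence controls $h$ over $|z|\leq\rho_2$. We may therefore normalize
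\begin{equation}\label{norm}
\sup_{|z|\geq\rho_2}e^{\eps r/2}|h|+N\sup_{|z|=\rho_1}|a|=1.
\end{equation}
Then $h$ is uniformly bounded everywhere, and $V$ is uniformly bounded over $|z|\leq\rho_1$.

We claim that, with $p=\lfloor\eps N/4\rfloor$,
\begin{equation}\label{adecay}
|a|\leq CN^{-1}|2z|^{-p}\qquad\text{for }\rho_1\leq|z|\leq1.
\end{equation}
Put $b=(2z)^pa$. Since $r\geq2N(|z|-\frac12)\geq N\log|2z|$, we have $|\dbar b|\leq Ce^{-\eps N(|z|-\rho_1)/2}$. Define
$$b_1(z)=\frac1\pi\int_{\rho_1<|\zeta|<1}\dbar b(\zeta)\left(\frac1{z-\zeta}-\frac1{z-\rho_1^2/\bar\zeta}\right)dA(\zeta).$$
On the circle $|\zeta|=\rho_1+s$, the absolute value of the kernel has integral at most $C\big(1+\log^+(s/\big||z|-|\zeta|\big|)\big)$. Hence $|b_1|\leq C/N$. The function $b-b_1$ is holomorphic in the annulus and $O(1/N)$ on its boundary, which proves \eqref{adecay}.

\emph{Limits.} Choose base points at which one of the two terms in \eqref{norm} is at least $\frac14$. If $r\to\infty$ at these points, a multiple of $h$ converges to a non-zero expanding tensor on a flat model, of growth at most $e^{\eps|z|/2}$. This contradicts Lemma \ref{flat}.

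Otherwise the limit is $B_A\times F$ with $A$ a half net. The tensors $h$ converge. So do the fields $V$, away from the cone fibers, and the functions $a$, after rescaling the base coordinate. The limits of $h$ and $a$ are not both zero. By \eqref{fiberest} and the bound in the hole, both the vertical part of the limiting $V$ and the difference between its horizontal part and the fiber average of that part are bounded. They satisfy \eqref{Veq}, so they extend across the cone fibers and vanish by the maximum principle. Thus $V=a\,\partial_z$, and $h$ is a TT tensor $q$ on $B_A$. By \eqref{pair}, $D_\gamma(q)\geq0$ for all $\gamma\in\C$. The bounds \eqref{norm} and \eqref{adecay} supply the remaining hypotheses of Lemma \ref{expand}(ii). So $a$ and $q$ vanish, which is a contradiction.
\end{proof}

Introduce the weight
$$m=\min\{1,e^{\eps(r-r_K)}\},$$
and let $m_i$ be its value at some point of $T_i$. Fix $\mu=3/4$. The Green's function in dimension four gives the local estimate
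\begin{equation}\label{green}
\int_{B_1}\rho^{\mu-2}|v|\leq C\int_{B_2}(|v|+|\L v|)
\end{equation}
on concentric balls of fixed radii.

\begin{prop}\label{dual}
For each sufficiently large $N$ there is a constant $C$ such that, for all large $K$ and all smooth symmetric $2$-tensors $v$ on $Y$,
$$\int m|v|\leq C\left(\int m|\L v|+\sum_im_i\max\{\langle S_i,v\rangle,0\}\right).$$
\end{prop}

\begin{proof}
Suppose that this fails for some $N$ along a sequence $K\to\infty$. Divide the base into cells of unit $\sigma$-size. Let $A_j$ and $e_j$ be the contributions of the $j$th cell to the left side and to the expression in parentheses. Then $\sum e_j=o(\sum A_j)$.

Let $d$ denote $\sigma$-distance. For large $N$, the sums $\sum_le^{-\eps d(j,l)/4}$ are bounded independently of $j$ and $K$. Averaging over $j$, we find a cell with $A_j>0$ such that
$$\sum_le^{-\eps d(j,l)/4}A_l\leq CA_j,\qquad\sum_le^{-\eps d(j,l)/4}e_l=o(A_j).$$
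Normalize $v$ to have unit $L^1$ norm over this cell, and take a limit based there. By local elliptic theory and \eqref{green}, $v$ converges locally in $L^1$, even with the weight $\rho^{\mu-2}$. So $-v$ converges to a non-zero expanding tensor $h$.

If $r$ stays bounded at the base points, the limit is a core and $|h|\leq Ce^{-3\eps r/4}$. This contradicts Lemma \ref{core}. Otherwise the limit is a product, on which $|h|\leq Ce^{5\eps d/4}$, where $d$ is now the distance from the base point. If this happened for a sequence $N\to\infty$, we could move the base points to the maxima of $e^{-2\eps d}|h|$ and take a further limit. The result would contradict Lemma \ref{flat}.
\end{proof}

Fix such an $N$ once and for all. Let $\mathcal E$ be the space of symmetric $2$-tensors $f$ on $Y-T$ for which $\rho^{2-\mu}f$ is bounded in the scale-invariant $C^{0,1/2}$ norm on balls of radius comparable to $\rho$. Let $\mathcal H$ be the space of bounded tensors $h$ for which $\rho^{1-\mu}\nabla h$ is bounded in the corresponding $C^{1,1/2}$ norm. These tensors extend to $Y$ with class $C^{0,\mu}$. All local norms are divided by $m$ before taking the supremum. Since
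\begin{equation}\label{kernel}
\int_{B(p,1)}\dist(p,\cdot)^{-3}\rho^{\mu-2}\leq C\rho(p)^{\mu-1},
\end{equation}
the Green's function and the Schauder estimates show that any $h=O(m)$ with $\L h\in\mathcal E$ as a distribution lies in $\mathcal H$, with the corresponding bound.

\begin{prop}\label{linear}
For all large $K$ and every $f\in\mathcal E$, there are $h\in\mathcal H$ and numbers $\delta_i\geq0$ such that
$$\tfrac12\L h+\sum_i\delta_iS_i=f,\qquad\|h\|+\max_i\frac{\delta_i}{m_i}\leq C\|f\|,$$
with $C$ independent of $K$. If $f$ is $\iota$-invariant, the solution may be taken to be so too.
\end{prop}

\begin{proof}
By \eqref{green} and Proposition \ref{dual},
$$\langle f,v\rangle\leq C\|f\|\left(\int m|\L v|+\sum_im_i\max\{\langle S_i,v\rangle,0\}\right)$$
for all smooth $v$. The right side is a sublinear function of $(\L v,(\langle S_i,v\rangle)_i)$. By the Hahn--Banach theorem,
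$$\langle f,v\rangle=\tfrac12\langle h,\L v\rangle+\sum_i\delta_i\langle S_i,v\rangle,$$
where $|h|\leq C\|f\|m$ and $0\leq\delta_i\leq C\|f\|m_i$. The $S_i$ are uniformly bounded in the unweighted local norms of $\mathcal E$, so the preceding regularity statement applies. Averaging gives invariance.
\end{proof}

\section{Angles and Einstein Metrics}\label{solve}

The positions of the tori must be among our unknowns. If $\zeta$ is a vector field along $T_i$, extend it into the tube by mollifying its coordinate components in $x$ at scale $|y|$, using an even kernel, and then cutting off. Call the result $\mathsf E\zeta$. It is smooth off $T_i$, and smooth everywhere if $\zeta$ is smooth. The map $\zeta\mapsto\Lie_{\mathsf E\zeta}g_0$ is bounded from $C^{1,\mu}$ to $\mathcal H$.

For test vector fields we use the norm
$$\|X\|_*=\int\left(\rho^{\mu-2}|\nabla X|+\rho^{2\mu-3}|X|\right).$$
By the weighted trace theorem \cite{mr}, restriction to $T_i$ is bounded from this norm to the Besov space $B^{1-\mu}_{1,1}(T_i)$, and $\mathsf E$ is a bounded right inverse. The dual of this Besov space is the H\"older space $C^{\mu-1}(T_i)$ of negative order. The operators $J_i:C^{1,\mu}\to C^{\mu-1}$ are uniformly invertible.

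Our unknown is an $\iota$-invariant triple $\mathsf u=(h,\xi,\delta)$. Here $h\in\mathcal H$, $\xi=(\xi_i)$ consists of $C^{1,\mu}$ normal fields along the $T_i$, and $\delta=(\delta_i)$ consists of real numbers. Data on $T_i$ are measured with the weight $1/m_i$. Put
$$\hat g=g_0+h+\sum_i\Lie_{\mathsf E\xi_i}g_0,\qquad g=\hat g-\sum_i\delta_iQ_i(\hat g),$$
and let $W$ be the vector field $-(\dv h-\frac12d\tr h)^\sharp$, formed using $g_0$. In the $i$th tube, define $\mathcal G_i$ by $G(g)=G(\hat g)+\delta_i\mathcal G_i$, extending this definition to $\delta_i=0$ by continuity. We will solve
\begin{gather}
E(g)+\tfrac12\Lie_Wg=0\qquad\text{on }Y-T,\label{eqA}\\
\int\langle\mathcal G_i,\hat\nabla\mathsf E\zeta\rangle_{\hat g}\,d\mathrm{vol}_{\hat g}=0\qquad\text{for all smooth normal fields $\zeta$ along $T_i$.}\label{eqB}
\end{gather}
The first is the Einstein equation with a gauge term. The second is the equation of motion of the tori.

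\begin{prop}\label{nonlinear}
For large $K$, equations \eqref{eqA} and \eqref{eqB} have a solution with all $\delta_i>0$, and with $\|\mathsf u\|\to0$ as $K\to\infty$.
\end{prop}

\begin{proof}
Near $T_i$, the Ricci tensor of $g$ is a sum of terms in
$$\partial^2\hat g,\qquad(\partial\hat g)^2,\qquad\rho^{-1}\partial\hat g,\qquad\rho^{-2},$$
whose coefficients are smooth functions of $\hat g$, $y/|y|$ and $\delta_i$. The last coefficient is the curvature of the frozen cone, and so vanishes. Thus the left side of \eqref{eqA} and the tensors $\mathcal G_i$ depend smoothly on $\mathsf u$, with size $O(\rho^{\mu-2})$ in the local H\"older norms. The Christoffel symbols of $\hat g$ are $O(\rho^{\mu-1})$. So the left side of \eqref{eqB} is bounded by $C\|\mathsf E\zeta\|_*$, and defines an element of $C^{\mu-1}(T_i)$.

The two equations therefore take the form $\Phi(\mathsf u)=0$, where $\Phi$ is a smooth map into the product of $\mathcal E$ and the spaces $C^{\mu-1}(T_i)$. Since $m\leq1$ and $m$ has bounded ratios on unit balls,
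$$\|\Phi'(\mathsf u)-\Phi'(0)\|\leq C\|\mathsf u\|$$
for small $\mathsf u$, uniformly in $K$.

When $\delta=0$ and $\hat g$ is smooth, \eqref{dirac} and the linearized Bianchi identity express the left side of \eqref{eqB} as
$$\pi\int_{T_i}\dv_{T_i}\zeta\;+\;\int G(\hat g)*\big(Q_i*\hat\nabla\mathsf E\zeta+\hat\nabla Q_i*\mathsf E\zeta\big),$$
where the stars denote algebraic contractions. The first term is $\pi$ times the first variation of area. It vanishes at $g_0$, and its derivative in the direction $\Lie_{\mathsf E\xi_i}g_0$ is $\pi\int\langle J_i\xi_i,\zeta\rangle$. The second term, and its derivative in this direction, are controlled by $\|E(g_0)\|_{C^1}$ on the tube. These derivative formul{\ae} extend from smooth to $C^{1,\mu}$ fields $\xi_i$ by mollification.

By \eqref{error}, the error is supported where $m=1$. Hence $\|\Phi(0)\|\to0$ as $K\to\infty$, and $\Phi'(0)=\mathcal D+o(1)$, where
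$$\mathcal D(h,\xi,\delta)=\Big(\tfrac12\L h+\sum_i\delta_iS_i,\ \big(\pi J_i\xi_i+\Lambda_i(h,\delta_i)\big)_i\Big)$$
with the $\Lambda_i$ uniformly bounded. Proposition \ref{linear} and the invertibility of the $J_i$ show that every right-hand side has a preimage under $\mathcal D$ with all $\delta_i\geq0$ and with uniformly controlled norm.

We now use the iteration for maps on convex cones \cite{rob}. Start with $h=0$, $\xi=0$ and $\delta_i=m_i/K$. Given $\mathsf u_n$, add such a preimage of $-\Phi(\mathsf u_n)$ to obtain $\mathsf u_{n+1}$. Then
$$\|\Phi(\mathsf u_{n+1})\|\leq C\big(o(1)+\|\mathsf u_n\|+\|\mathsf u_{n+1}\|\big)\|\Phi(\mathsf u_n)\|.$$
For large $K$ the iteration converges geometrically, to a solution of norm at most $C\|\Phi(\mathsf u_0)\|$. The $\delta_i$ never decrease, so they remain positive.
\end{proof}

Off $T$, equation \eqref{eqA} is elliptic in $h$, so the solution is smooth there. It remains to remove the gauge term. The usual maximum principle argument is not enough, because $W$ might be singular along $T$. The following identity uses the constancy of the cone angles.

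\begin{lem}\label{tangent}
If $\zeta$ is a smooth vector field tangent to $T_i$, and $X=\mathsf E\zeta$, then
$$\int_{Y-T}\langle G(g),\Lie_Xg\rangle_g\,d\mathrm{vol}_g=0 .$$
\end{lem}

\begin{proof}
Since $X$ has no $y$-component, $\Lie_Xg=O(\rho^{\mu-1})$. The integrand is thus $O(\rho^{2\mu-3})$, which is integrable. By mollification and dominated convergence, we may assume that $\hat g$ is smooth. Then $\Lie_Xg$ is bounded.

The field $X$ is tangent to the hypersurface $U_s=\{|y|=s\}$. Let $\mathbf n$, $\mathrm{I}$ and $\mathrm{II}$ be its unit normal and its first and second fundamental forms. As $G(g)$ is divergence-free, the integral over $\{|y|>s\}$ is a constant multiple of $\int_{U_s}\Ric(\mathbf n,X)$. By the Codazzi equation, this is in turn a constant multiple of
$$\int_{U_s}\big\langle\mathrm{II}-(\tr\mathrm{II})\,\mathrm{I},\ \Lie_X\mathrm{I}\big\rangle .$$
With frozen coefficients, $U_s$ is the product of a plane with a curve going once around the tip of a flat cone of angle $2\pi\beta_i$, where $\beta_i=\sqrt{1-\delta_i}$. Let $\varkappa$ be the geodesic curvature of this curve. Then the integrand is $-2\varkappa\dv_{T_i}\zeta+O(1)$, while $U_s$ has volume $O(s)$. The total curvature of the curve is $2\pi\beta_i$. So the integral tends to $-4\pi\beta_i\int_{T_i}\dv_{T_i}\zeta=0$.
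\end{proof}

\begin{prop}\label{gauge}
For large $K$, the solution of Proposition \ref{nonlinear} has $W=0$.
\end{prop}

\begin{proof}
Put $\omega=\sup\rho^{1-\mu}|W|$, which is finite. Off $T$, the Bianchi identity applied to \eqref{eqA} gives $\nabla^*\nabla W-\Ric(W)=0$ with respect to $g$. Scaled interior estimates then give
$$|\nabla W|+|G(g)|\leq C\omega\rho^{\mu-2}.$$
We claim that, for every smooth vector field $X$ on $Y$,
\begin{equation}\label{small}
\left|\int\langle G(g),\Lie_Xg_0\rangle_{g_0}\,d\mathrm{vol}_{g_0}\right|\leq C\|\mathsf u\|\,\omega\,\|X\|_* .
\end{equation}
Write $X=X_0+X_\top+X_\perp$, where $X_\top$ and $X_\perp$ are obtained by applying $\mathsf E$ to the tangential and normal parts of $X|_T$. Each summand has norm at most $C\|X\|_*$.

The field $X_0$ vanishes on $T$. Integration by parts gives $\int\langle G(g),\Lie_{X_0}g\rangle_g\,d\mathrm{vol}_g=0$, since the boundary term on $\{\rho=s\}$ is $O(s^\mu)$. Replacing $g$ by $g_0$ in the Lie derivative, the inner product and the volume form changes the integrand by at most
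$$C\|\mathsf u\|\,\omega\,\rho^{\mu-2}\big(|\nabla X_0|+\rho^{-1}|X_0|\big).$$
Hardy's inequality $\int\rho^{\mu-3}|X_0|\leq C\|X_0\|_*$ now gives \eqref{small} for $X_0$.

For $X_\top$ we use Lemma \ref{tangent} instead. For $X_\perp$, the Bianchi identity for $\hat g$ holds weakly across $T$, again by mollification and dominated convergence. Together with \eqref{eqB}, it gives $\int\langle G(g),\Lie_{X_\perp}\hat g\rangle_{\hat g}\,d\mathrm{vol}_{\hat g}=0$. In both cases the same replacement costs at most
$$C\|\mathsf u\|\,\omega\,\rho^{\mu-2}\big(|\nabla X_\bullet|+\rho^{\mu-1}|X_\bullet|\big),$$
where $X_\bullet$ is the field in question. This proves \eqref{small}.

By \eqref{eqA}, $G(g)$ differs from $-\frac12\Lie_Wg_0+\frac12(\dv W)g_0$ by at most $C\|\mathsf u\|\omega\rho^{\mu-2}$. Also $W$ belongs to $W^{1,1}$ across $T$. So \eqref{small} implies
$$|\langle W,\square X\rangle|\leq C\|\mathsf u\|\,\omega\,\|X\|_*,\qquad\square=\nabla^*\nabla-\Ric(g_0),$$
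where all operators now refer to $g_0$. For large $K$ we have $-\Ric(g_0)\geq\frac12$. The Green's function of $\square$ is therefore dominated by that of the scalar operator $\nabla^*\nabla+\frac12$, whose integral is $2$. Bounded geometry and \eqref{kernel} show that its columns with pole at $p\notin T$ have $\|\cdot\|_*$-norm at most $C\rho(p)^{\mu-1}$, uniformly in $K$. Approximating them by smooth fields $X$, we obtain
$$\omega\leq C\|\mathsf u\|\,\omega .$$
Since $\|\mathsf u\|\to0$, it follows that $\omega=0$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $K$ large. By Propositions \ref{nonlinear} and \ref{gauge}, $g$ is an $\iota$-invariant smooth orbifold metric on $Y-T$ with $\Ric=-g$. Near $T_i$ it equals $\hat g-\delta_iQ_i(\hat g)$, where $\hat g$ is of class $C^{0,3/4}$. At any point of $T_i$, a linear change of coordinates therefore puts it in the form \eqref{def}, with $\beta=\sqrt{1-\delta_i}$. Since $\delta_i>0$ and $\max\delta_i\to0$, the cone angles lie in $(2\pi-\eta,2\pi)$ for large $K$.

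The metric descends to $Y/\iota=M$. Its singular set consists of the images of the cone fibers, of the fixed tori of $\iota$, and of the $T_i$. These surfaces are mutually disjoint in $Y$, and $\iota$ permutes the cone fibers and the $T_i$ without preserving any of them. Their images are thus disjoint smoothly embedded surfaces in $M$, of types (i), (ii) and (iii) respectively.
\end{proof}

The surface produced here has very many components, and the argument gives no useful bound on their number. It does not decide whether $\Sigma$ can be taken connected, or whether the orientability of $M$ can be dropped.

\end{document}
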